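\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newcommand{\com}{\mathbb{C}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\rat}{\mathbb{Q}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ddb}{i\partial\bar\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

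\begin{document}

\title[K\"ahler-Einstein Fano manifolds with the same invariants]
{K\"ahler-Einstein Fano Manifolds with the Same Gromov-Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two rigid K\"ahler-Einstein Fano manifolds of Picard number
two that are symplectically deformation equivalent but not isomorphic.
They have the same Gromov-Witten invariants in all genera, yet they lie in
different deformation families and are distinct isolated points of the
K-moduli space. By taking products, we obtain arbitrarily many components
of a K-moduli space within one symplectic deformation class.
\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry and the theory of K\"ahler-Einstein metrics each offer a
way of organizing Fano manifolds. The first attaches to a Fano manifold $X$
a generating series of genus zero Gromov-Witten invariants, the
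{\em quantum period}
$$G_X(t)=1+\sum_{\beta}
\langle [\mathrm{pt}]\,\psi^{-K_X\cdot\beta-2}\rangle_{0,1,\beta}\
t^{-K_X\cdot\beta}.$$
The classification program of Coates, Corti, Galkin, Golyshev, and Kasprzyk
\cite{CCGGK} is built on this series. The second singles out the
K-polystable Fano varieties and assembles them into projective
{\em K-moduli spaces} \cite{Xu}.

It has been conjectured that the quantum period determines the deformation
family (see \cite{CKV}), and the computations of \cite{CCGK} confirm this
for threefolds. One can pose a much weaker form of the problem by
restricting to K\"ahler-Einstein manifolds and allowing all Gromov-Witten
invariants, or even the symplectic deformation class itself. Do these data
determine the deformation family, or at least the connected component of
the K-moduli space?

We show that they determine neither. Let $S$ be the tautological bundle on
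the Grassmannian $\Gr(15,N)$, and let $\cv$ be the bundle of traceless
endomorphisms of $S$, equipped with the trace form. The variety of maximal
isotropic subspaces in the fibers of $\cv$ has two connected components,
$X_+(N)$ and $X_-(N)$. Our main result, Theorem \ref{main}, says that for
all large $N$:
\begin{enumerate}
\item[(1)] $X_+(N)$ and $X_-(N)$ are rigid K\"ahler-Einstein Fano manifolds
of Picard number two;
\item[(2)] they are symplectically deformation equivalent, so they have the
same Gromov-Witten invariants in all genera;
\item[(3)] they lie in different deformation families and in different
connected components of the K-moduli space.
\end{enumerate}
The choice of a component is the choice of an orientation of $\cv$. The
point of the construction is that this orientation can be reversed by a
smooth isometry but not by a holomorphic one.

In section 2, we collect the known results that we need about deformation
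families, symplectic invariance, and spinor varieties.

In section 3, we show that $X_+(N)$ and $X_-(N)$ are rigid Fano manifolds.
An isomorphism between them would give a holomorphic isometry of $\cv$ of
determinant $-1$. None exists, because $\cv$ has even rank and only scalar
endomorphisms.

In section 4, we construct a smooth isometry of determinant $-1$. It is the
reflection defined by a nowhere vanishing traceless Hermitian endomorphism
of $S$. The base has very large dimension compared to the rank of $\cv$, so
general position does not provide such an endomorphism. We obtain it from a
$U(15)$-equivariant self-map of degree zero of the sphere of traceless
Hermitian matrices.

In section 5, we prove an existence theorem for K\"ahler-Einstein metrics
on bundles over $\Gr(n,N)$ with a $d$-dimensional K\"ahler-Einstein fiber.
The Einstein equation reduces to the equation
$$\det\left(I-\frac{m_\nu}{N}\right)^{N-n}\Ric(\nu)^d=\nu$$
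for a volume form $\nu$ on the fiber, where $m_\nu$ is a matrix-valued
moment map. Since $m_\nu$ is traceless, the first factor tends to $1$ as
$N$ grows, and the implicit function theorem applies.

In section 6, we combine these results. We also produce, for every $r$, a
symplectic deformation class that contains $2^r$ isolated points of a
K-moduli space.

Our argument does not make the threshold for the K\"ahler-Einstein property
explicit. We do not decide whether the two Einstein forms are themselves
symplectomorphic, or whether $X_+(N)$ and $X_-(N)$ can be joined through
manifolds that are not Fano. We say nothing about Picard number one.

The closest earlier examples that we know are of two kinds. Borel and
Hirzebruch \cite{BH} found diffeomorphic homogeneous Fano manifolds that
are not deformation equivalent, but these are told apart by Chern numbers.
Among surfaces of general type, Catanese \cite{Ca} showed that the surfaces
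of Manetti \cite{Man} are symplectomorphic without being deformation
equivalent. The two actions on a spinor variety that we compare come from
homomorphisms to an even special orthogonal group that are conjugate
element by element but not conjugate, a phenomenon studied by Larsen
\cite{La}. Equivariant maps of degree zero go back to Conner and Floyd
\cite{CF} and, for general connected groups, to Hsiang and Hsiang
\cite{HH}. For symmetric groups they are studied in \cite{AK,AKu},
following \"Ozaydin \cite{Oz}. Related questions about classifying spaces
are treated in \cite{JMO}. The reduction of the Einstein equation to a
fiber follows Koiso and Sakane \cite{KS} and Podest\`a and Spiro \cite{PS},
who consider torus actions. Perturbation from the fiber is familiar from
the work of Hong \cite{Ho} and of Dervan and Sektnan \cite{DS}. There the
manifold is fixed and the K\"ahler class varies, while here the class stays
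anticanonical and the dimension of the base grows.

We work over the complex numbers throughout.

\section{Background}

\subsection{Deformation Families}

\begin{definition}
A Fano manifold $X$ is {\em rigid} if $H^1(X,T_X)=0$. Two Fano manifolds
lie in the same {\em deformation family} if they can be joined by a chain
of smooth projective families with Fano fibers over connected bases.
\end{definition}

We use two facts about K-moduli. A K\"ahler-Einstein Fano manifold is
K-polystable \cite{Be}. The K-semistable Fano varieties of fixed dimension
and volume form an algebraic stack of finite type, whose closed points are
the K-polystable varieties and whose good moduli space is the K-moduli
space \cite{Xu}.

\begin{lemma}\label{families}
Let $X$ and $X'$ be rigid Fano manifolds that are not isomorphic.
\begin{enumerate}
\item[(1)] $X$ and $X'$ lie in different deformation families.
\item[(2)] If both are K\"ahler-Einstein, with the same dimension and
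volume, then they are distinct isolated points of the K-moduli space.
\end{enumerate}
\end{lemma}

\begin{proof}
Every Fano manifold $Z$ has $H^2(Z,T_Z)=0$ by Akizuki-Nakano vanishing.
The algebraic stack of Fano manifolds is therefore smooth, and its
connected components are irreducible. A rigid manifold is an open point of
this stack. An irreducible space has at most one open point, which gives
(1).

In the situation of (2), the point $[X]$ of the stack of K-semistable
varieties is closed. It is also open, because smoothness is an open
condition and $X$ is rigid. Hence it is a connected component, and so is
$[X']$. A stack and its good moduli space have the same connected
components.
\end{proof}

\subsection{Symplectic Invariance}

\begin{definition}
Two projective manifolds $X$ and $X'$ are {\em symplectically deformation
equivalent} if there are K\"ahler forms $\Omega$, $\Omega'$ on them and a
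diffeomorphism $\Phi:X\to X'$ such that $\Omega$ and $\Phi^*\Omega'$ are
joined by a path of symplectic forms.
\end{definition}

The K\"ahler forms on a manifold form a convex set, so the choice of
$\Omega$ and $\Omega'$ is immaterial. Such a $\Phi$ preserves Chern
classes.

The Gromov-Witten classes
$$H^*(X,\rat)^{\otimes m}\to H^*(\overline{\mathcal M}_{g,m},\rat)$$
of a closed symplectic manifold are constant along paths of symplectic
forms \cite{FO,LT1}. For a projective manifold they agree with the
algebraic classes \cite{LT2,Si}, and they determine the descendant
invariants \cite{KM}. We therefore have the following.

\begin{theorem}\label{invariance}
A symplectic deformation equivalence $\Phi:X\to X'$ identifies the
Gromov-Witten classes and the descendant invariants of $X$ and $X'$ in all
genera and curve classes. If $X$ and $X'$ are Fano, then $G_X=G_{X'}$.
\end{theorem}

\subsection{Spinor Varieties}

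Let $V$ be a vector space of dimension $2k\geq 10$ with a nondegenerate
symmetric bilinear form. The variety of $k$-dimensional isotropic subspaces
of $V$ has two components, the {\em spinor varieties} $F_+$ and $F_-$. Each
is homogeneous under $SO(V)$, and an isometry of determinant $-1$ exchanges
them. We will use the following standard facts. The statements on
cohomology and automorphisms are in \cite{Bo,De}.

\begin{theorem}\label{spinor}
Let $F=F_+$ or $F_-$, and let $W$ be its tautological subbundle.
\begin{enumerate}
\item[(1)] $F$ is a Fano manifold of Picard number one with
$T_F=\Lambda^2W^\vee$. Any two points of $F$ are joined by a chain of
curves of anticanonical degree $2k-2$.
\item[(2)] $H^0(F,T_F)=\Lambda^2V$, and $H^i(F,T_F)=H^i(F,\oh_F)=0$ for
$i>0$.
\item[(3)] $\Aut(F)=SO(V)/\{\pm1\}$.
\end{enumerate}
A Grassmannian $\Gr(n,N)$ is rigid, and its automorphism group is $PGL_N$
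if $N\neq 2n$.
\end{theorem}

By (3), an isomorphism $F_\epsilon\to F_{\epsilon'}$ is induced by an
isometry of $V$. This isometry is unique up to sign and has determinant
$\epsilon\epsilon'$.

\section{Spinor Bundles}

\subsection{Associated Bundles}

Let $G=GL_n(\com)$ and $K=U(n)$. Let $Y=\Gr(n,N)$ with $N\geq n+2$, let $S$
be the tautological subbundle, and let $\oh(1)=\det S^\vee$. The frame
bundle $P$ of $S$ is the space of $N\times n$ matrices of rank $n$. For a
space $F$ with an action of $G$, the associated bundle $P\times_GF$ is the
quotient of $P\times F$ by the relation $(Zg,x)\sim(Z,gx)$. The group
$GL_N$ acts on it, covering its action on $Y$.

\begin{lemma}\label{cohomology}
Let $U$ be a representation of $G$ on which scalar matrices act trivially,
and let $\cu=P\times_GU$. Then $H^0(Y,\cu)=U^G$ and $H^1(Y,\cu)=0$.
\end{lemma}

\begin{proof}
Since $G$ is reductive and $P\to Y$ is a principal $G$-bundle,
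$$H^i(Y,\cu)=\left(H^i(P,\oh_P)\otimes U\right)^G.$$
The complement of $P$ in the space of all $N\times n$ matrices has
codimension $N-n+1\geq3$. So $H^1(P,\oh_P)=0$, and $H^0(P,\oh_P)$ is the
ring of polynomials in the matrix entries. The only polynomials invariant
under scalar matrices are the constants.
\end{proof}

For the rest of this section and in section 4, we take $n=15$. Let $V$ be
the space of traceless $n\times n$ matrices, with the form
$(x,y)=\tr(xy)$ and the conjugation action of $G$. Then
$$\dim V=224=2k,\qquad k=112.$$
The group $G$ is connected, so it acts through $SO(V)$ and preserves each
of $F_+$ and $F_-$. The representation $V$ is irreducible and nontrivial,
and its invariant form is symmetric. Schur's lemma gives
\begin{equation}\label{schur}
V^G=0,\qquad \End(V)^G=\com,\qquad (\Lambda^2V)^G=0.
\end{equation}

\begin{definition}
Let $\cv=P\times_GV$ be the bundle of traceless endomorphisms of $S$. The
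{\em spinor bundles} are
$$X_\pm(N)=P\times_GF_\pm.$$
We write $\pi:X_\pm(N)\to Y$ for the projection and $\cw\subset\pi^*\cv$
for the tautological isotropic subbundle.
\end{definition}

These are projective manifolds of Picard number two and dimension
$15(N-15)+6216$.

\subsection{Positivity and Rigidity}

\begin{proposition}\label{fano}
Let $N\geq1777$ and $X=X_\pm(N)$. Then $X$ is a Fano manifold. Every
irreducible curve $C\subset X$ with $-K_X\cdot C\leq222$ lies in a fiber of
$\pi$.
\end{proposition}

\begin{proof}
Let $L=\pi^*\oh(1)$ and $M=\det\cw^\vee\otimes L^{n-1}$. The nonzero
weights of $V$ are the $e_i-e_j$, each occurring once. Hence every
coordinate of every weight of $\Lambda^kV$ is at least $-(n-1)$, and
$\Lambda^kV\otimes\det^{n-1}$ is a polynomial representation. It follows
that $\Lambda^k\cv^\vee\otimes\oh(n-1)$ is a direct sum of Schur functors
of $S^\vee$, so it is globally generated. The line bundle $M$ is a quotient
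of its pullback, and thus $M$ is nef.

The bundle $M$ is also $\pi$-ample, so $M+tL$ is ample for large $t$.
Taking convex combinations with $M$, we see that $M+tL$ is ample for every
rational $t>0$. From $T_{X/Y}=\Lambda^2\cw^\vee$ and $(n-1)(k-1)=1554$, we
get
$$-K_X=NL+(k-1)\det\cw^\vee=(N-1554)L+111M.$$
This class is ample. If $C$ does not lie in a fiber, then $L\cdot C\geq1$,
so $-K_X\cdot C\geq N-1554\geq223$.
\end{proof}

\begin{proposition}\label{rigid}
For $X=X_\pm(N)$, we have $H^1(X,T_X)=0$.
\end{proposition}

\begin{proof}
By Theorem \ref{spinor}, the Leray spectral sequence, and Lemma
\ref{cohomology},
\begin{align*}
H^1(X,T_{X/Y})&=H^1(Y,\Lambda^2\cv)=0,\\
H^1(X,\pi^*T_Y)&=H^1(Y,T_Y)=0.
\end{align*}
The bundle $T_X$ is an extension of $\pi^*T_Y$ by $T_{X/Y}$.
\end{proof}

\subsection{Isomorphisms}

It is no harder to treat products. Fix distinct integers
$N_1,\dots,N_r\geq1777$. For $\epsilon\in\{+,-\}^r$, let
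$$X_\epsilon=X_{\epsilon_1}(N_1)\times\dots\times X_{\epsilon_r}(N_r).$$
This is a Fano manifold, and it is rigid by the K\"unneth formula.

\begin{theorem}\label{distinct}
If $X_\epsilon\cong X_{\epsilon'}$, then $\epsilon=\epsilon'$.
\end{theorem}

\begin{proof}
An isomorphism between two products of Fano manifolds of Picard number one
permutes the edges of the nef cones, and these edges define the projections
to the factors. So it is a permutation of the factors followed by a product
of isomorphisms. We will use this remark twice.

Let $\varphi:X_\epsilon\to X_{\epsilon'}$ be an isomorphism. Both sides are
fibered over $B=\prod_i\Gr(15,N_i)$. By Proposition \ref{fano} and Theorem
\ref{spinor}(1), two points lie in the same fiber exactly when they are
joined by a chain of curves of anticanonical degree at most $222$.
Therefore $\varphi$ and its inverse take fibers to fibers, and $\varphi$
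descends to an automorphism of $B$. The factors of $B$ have different
dimensions, so this automorphism lies in $\prod_iPGL_{N_i}$. It thus lifts
to $X_{\epsilon'}$, and we may suppose that $\varphi$ covers the identity
of $B$.

Let $\cv_i$ be the pullback of $\cv$ from the $i$th factor of $B$. On each
fiber, $\varphi$ is given by a permutation $\sigma$ of the factors together
with isometries from the fiber of $\cv_i$ to the fiber of
$\cv_{\sigma(i)}$, each determined up to sign. The permutation is constant
because $B$ is connected. The two choices of sign form an unramified double
cover of $B$, which is trivial because $B$ is simply connected. So
$\varphi$ is induced by holomorphic isometries
$$a_i:\cv_i\to\cv_{\sigma(i)}.$$
By Lemma \ref{cohomology}, (\ref{schur}), and the K\"unneth formula,
$\Hom(\cv_i,\cv_j)$ is zero for $i\neq j$ and consists of scalars for
$i=j$. Hence $\sigma$ is the identity and $a_i=\pm1$. Such an isometry
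fixes every subspace, so $\epsilon_i=\epsilon_i'$.
\end{proof}

\section{Reversing the Orientation}

Let $V_\real\subset V$ be the Euclidean space of traceless Hermitian
matrices. Let $\ft\subset V_\real$ be the subspace of diagonal matrices, on
which the symmetric group $\sym_n$ acts. We write $\Sigma(E)$ for the unit
sphere of a Euclidean space $E$. Recall that $n=15$.

\subsection{Equivariant Maps of Degree Zero}

The following is a case of a theorem of Avvakumov and Karasev \cite{AK}. We
include a direct proof.

\begin{lemma}\label{weyl}
There is a continuous $\sym_n$-equivariant map
$f:\Sigma(\ft)\to\Sigma(\ft)$ of degree zero.
\end{lemma}

\begin{proof}
We modify the identity near some orbits. Let
$H=\sym_a\times\sym_b\times\sym_c$, where $a,b,c$ are positive and
$a+b+c=n$. The fixed space $E=\ft^H$ is a plane, which we identify with
$\com$. Pick $u\in\Sigma(E)$ whose stabilizer is exactly $H$. Write
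$x=x'+x''$ with $x'\in E$ and $x''\in E^\perp$, and put $\hat x=x'/|x'|$
when $x'\neq0$. For a short open arc $J\subset\Sigma(E)$ around $u$ and a
small $\delta>0$, the set
$$D=\{x\in\Sigma(\ft):\ |x''|<\delta,\ \hat x\in J\}$$
is $H$-invariant and is disjoint from $wD$ for all $w\notin H$.

Given an integer $l$, choose a smooth monotone function $\theta$ on $J$
that equals $0$ near one end and $2\pi l$ near the other, with
$\theta'\neq0$ wherever $\theta$ is an odd multiple of $\pi$. Choose a
smooth function $\chi$ that equals $1$ near $0$ and vanishes on
$[\delta/2,\infty)$. On $D$, let
$$v(x)=\chi(|x''|)\left(e^{i\theta(\hat x)}-1\right)\hat x\in E.$$
This map is $H$-equivariant and has compact support. So it extends to an
equivariant map $v:\Sigma(\ft)\to\ft$ supported in the translates of $D$.

Consider
$$\Theta:\Sigma(\ft)\times[0,1]\to\ft,\qquad \Theta(x,t)=x+tv(x).$$
On $D\times[0,1]$, the $E^\perp$-component of $\Theta$ is $x''$. Where
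$x''=0$, the $E$-component is $(1-t+te^{i\theta(x)})x$. The zeros of
$\Theta$ in $D\times[0,1]$ are therefore the $|l|$ points at which $x''=0$,
$t=\frac12$, and $\theta$ is an odd multiple of $\pi$. They are
nondegenerate, and up to a fixed choice of orientation each has the sign of
$l$. A permutation $w$ multiplies the orientations of both the source and
the target of $\Theta$ by $\operatorname{sgn}(w)$, so the translated zeros
have this same sign. The signed number of zeros of $\Theta$ is thus
$\pm l\,[\sym_n:H]$.

Now perform this construction for each of the five subgroups in the table,
$$\begin{array}{c|ccccc}
(a,b,c)&(1,1,13)&(1,2,12)&(3,3,9)&(5,5,5)&(1,7,7)\\ \hline
[\sym_{15}:H]&210&1365&100100&756756&51480
\end{array}$$
with disjoint supports, and let $v$ be the sum of the five maps. The map
$\Theta(\cdot,1)$ has no zeros, so we may define
$f=\Theta(\cdot,1)/|\Theta(\cdot,1)|$. Its degree differs from that of the
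identity by the signed number of zeros of $\Theta$:
$$\deg f=1+\sum_{j=1}^5\pm l_j\,[\sym_n:H_j].$$
We have $210=2\cdot3\cdot5\cdot7$, and the other four indices are prime to
$2$, $3$, $5$, and $7$, respectively. So the five indices generate the unit
ideal, and we can choose the $l_j$ to make $\deg f=0$.
\end{proof}

\begin{proposition}\label{null}
There is a continuous $K$-equivariant map
$\tilde f:\Sigma(V_\real)\to\Sigma(V_\real)$ that is homotopic, not
necessarily equivariantly, to a constant.
\end{proposition}

\begin{proof}
Let $T\subset K$ be the diagonal torus, and consider the surjection
$$q:K/T\times\Sigma(\ft)\to\Sigma(V_\real),\qquad q(gT,x)=gxg^{-1}$$
between closed orientable manifolds of dimension $n^2-2$. With $f$ as in
Lemma \ref{weyl}, define $\tilde f(gxg^{-1})=gf(x)g^{-1}$. Equivariance
forces two entries of $f(x)$ to be equal whenever the same two entries of
$x$ are. So $f(x)$ commutes with the centralizer of $x$. Since conjugate
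elements of $\ft$ differ by a permutation, $\tilde f$ is well defined. It
satisfies
\begin{equation}\label{square}
\tilde f\circ q=q\circ(\id\times f),
\end{equation}
and it is continuous because $q$ is a quotient map.

The group $\sym_n$ acts freely on the source of $q$ by
$w(gT,x)=(gw^{-1}T,wx)$, and $q$ is invariant. A transposition reverses the
orientation of each of the two factors, so this action preserves
orientation. A matrix with distinct eigenvalues is a regular value of $q$,
and its preimage is a single orbit. Hence $\deg q=\pm n!\neq0$. By
(\ref{square}), $\deg\tilde f=\deg f=0$. A self-map of a sphere of degree
zero is homotopic to a constant.
\end{proof}

\subsection{Sections of the Adjoint Bundle}

The standard Hermitian metric on $S$ reduces its structure group to $K$.
Let $\cv_\real$ be the bundle of traceless Hermitian endomorphisms of $S$.
It is a Euclidean bundle with complexification $\cv$.

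\begin{theorem}\label{section}
For every $N$, the bundle $\cv_\real$ on $\Gr(15,N)$ has a smooth nowhere
vanishing section.
\end{theorem}

\begin{proof}
Since $\tilde f$ is equivariant, it induces a fiber-preserving self-map of
the unit sphere bundle of $\cv_\real$. We denote this map by $\tilde f$ as
well. Fix a finite cell decomposition of $Y$, and suppose that $s$ is a
section of the sphere bundle over the $(j-1)$-skeleton. Pull the principal
$K$-bundle back to a closed $j$-cell and trivialize it. On the boundary of
the cell, $s$ becomes a map $S^{j-1}\to\Sigma(V_\real)$, and its
composition with $\tilde f$ is homotopic to a constant. Therefore the
section $\tilde f\circ s$ extends over the $j$-skeleton.

Starting from any section over the $0$-skeleton, we reach a continuous unit
section over $Y$ after finitely many steps. A sufficiently close smooth
section has no zeros.
\end{proof}

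\subsection{Deformation of Symplectic Forms}

\begin{theorem}\label{equivalent}
$X_+(N)$ and $X_-(N)$ are symplectically deformation equivalent.
\end{theorem}

\begin{proof}
Let $s$ be as in Theorem \ref{section}. Then $(s,s)>0$ everywhere, and
$$x\mapsto x-2\frac{(x,s)}{(s,s)}\,s$$
is a smooth complex-linear isometry of $\cv$ of determinant $-1$. It
induces a diffeomorphism $\Phi:X_+(N)\to X_-(N)$ over $Y$ that is
biholomorphic on each fiber.

We now apply Thurston's argument \cite{Th}. Choose K\"ahler forms
$\Omega_\pm$ on $X_\pm(N)$ and $\omega_Y$ on $Y$. For $0\leq\tau\leq1$, the
closed form
$$\eta_\tau=(1-\tau)\Omega_++\tau\Phi^*\Omega_-$$
restricts to a K\"ahler form on each fiber. The top power of
$\eta_\tau+t\pi^*\omega_Y$ is a polynomial in $t$ whose leading coefficient
is a positive multiple of
$$(\pi^*\omega_Y)^{\dim Y}\wedge\eta_\tau^{\dim F_+},$$
which is a volume form. By compactness, there is a $t_0>0$ such that
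$\eta_\tau+t_0\pi^*\omega_Y$ is symplectic for all $\tau$. The forms
$\Omega_\pm+t\pi^*\omega_Y$ are K\"ahler for all $t\geq0$. So the three
line segments that successively join
$$\Omega_+,\quad \Omega_++t_0\pi^*\omega_Y,\quad
\Phi^*(\Omega_-+t_0\pi^*\omega_Y),\quad \Phi^*\Omega_-$$
consist of symplectic forms.
\end{proof}

\section{K\"ahler-Einstein Metrics}

In this section, $n$ is arbitrary. Let $F$ be a Fano manifold of dimension
$d$ with an action of $G$ under which scalar matrices act trivially, and
let $X=P\times_GF$.

For a smooth positive volume form $\nu$ on a complex manifold, write
$\Ric(\nu)=-\ddb\log\nu$, where $\nu$ stands for its density in holomorphic
coordinates. If the form $\Ric(\nu)$ is positive and its top power is a
constant multiple of $\nu$, then it is a K\"ahler-Einstein form with
Einstein constant $1$.

\subsection{Reduction to the Fiber}

\begin{definition}
Let $\nu$ be a $K$-invariant volume form on $F$. Its {\em moment map}
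$m_\nu$ is the map from $F$ to Hermitian $n\times n$ matrices determined by
$$\tr(m_\nu\xi)=\frac{d}{dt}\Big|_{t=0}
\log\frac{\exp(t\xi/2)^*\nu}{\nu}$$
for all Hermitian $\xi$.
\end{definition}

The map $m_\nu$ is $K$-equivariant. Taking $\xi=I$ shows that
$\tr m_\nu=0$. If $\xi_F$ is the vector field generated by $\xi$, then
\begin{equation}\label{moment}
\tr(m_{e^{-\phi}\nu}\,\xi)=\tr(m_\nu\xi)-\tfrac12\xi_F(\phi).
\end{equation}

\begin{lemma}\label{reduction}
Suppose that $\Ric(\nu)>0$, that $NI-m_\nu$ is everywhere positive
definite, and that
\begin{equation}\label{einstein}
\det\left(I-\frac{m_\nu}{N}\right)^{N-n}\Ric(\nu)^d=\nu.
\end{equation}
Then $X$ is a K\"ahler-Einstein Fano manifold.
\end{lemma}

\begin{proof}
A unitary frame of $S$ identifies a fiber of $X$ with $F$. Since $\nu$ is
$K$-invariant, this gives a well-defined volume form on each fiber. Let
$\nu_X$ be the product of these forms with the $U(N)$-invariant volume form
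of $Y$. Then $\nu_X$ is $U(N)$-invariant. Because $U(N)$ is transitive on
$Y$, it suffices to compute $\Ric(\nu_X)$ along one fiber.

Use the chart of $Y$ in which an $(N-n)\times n$ matrix $z$ corresponds to
the frame $Z=\binom{I}{z}$. This frame trivializes $X$ holomorphically over
the chart, with coordinates $(z,x)$. Let $h=(I+z^*z)^{1/2}$. The frame
$Zh^{-1}$ is unitary, and $(Z,x)\sim(Zh^{-1},hx)$. So, with $d\lambda$ the
Euclidean volume form,
$$\nu_X=\det(I+z^*z)^{-N}\,d\lambda(z)\wedge h^*\nu.$$
Since $h=\exp(z^*z/2)+O(|z|^4)$, we obtain
$$-\log\nu_X=-\log\nu+\tr\left((NI-m_\nu(x))\,z^*z\right)+O(|z|^4).$$

Along $z=0$, the form $\Ric(\nu_X)$ therefore has no mixed terms. It is the
sum of $\Ric(\nu)$ and the $(1,1)$-form associated with the Hermitian form
$z\mapsto\tr((NI-m_\nu)z^*z)$. The latter form is a direct sum over the
$N-n$ rows of $z$. It is positive definite, with determinant
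$\det(NI-m_\nu)^{N-n}$. Hence $\Ric(\nu_X)>0$, and along $z=0$ its top
power is a constant multiple of
$$\det(NI-m_\nu)^{N-n}\,d\lambda\wedge\Ric(\nu)^d.$$
By (\ref{einstein}), this is a constant multiple of
$d\lambda\wedge\nu=\nu_X$.
\end{proof}

\subsection{Solution of the Fiber Equation}

We use Matsushima's theorem \cite{Mat} in the following form. Let
$\omega_0$ be a K\"ahler-Einstein form with Einstein constant $1$ on a
compact complex manifold, and let $\Delta\phi=\tr_{\omega_0}(\ddb\phi)$. If
$(\Delta+1)\phi=0$, then the $(1,0)$-part of the gradient of $\phi$ is a
holomorphic vector field.

\begin{theorem}\label{ke}
Suppose that $F$ has a $K$-invariant K\"ahler-Einstein metric and that
$H^0(F,T_F)^G=0$. Then the bundle $P\times_GF$ over $\Gr(n,N)$ is a
K\"ahler-Einstein Fano manifold for all sufficiently large $N$.
\end{theorem}

\begin{proof}
Let $\omega_0$ be the invariant metric, scaled to have Einstein constant
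$1$. We look for $\nu=e^{-\phi}\omega_0^d$ with $\phi$ a $K$-invariant real
function, so that $\Ric(\nu)=\omega_0+\ddb\phi$. Write $m(\phi)=m_\nu$. By
(\ref{moment}), $m(\phi)$ is an affine function of the first derivatives of
$\phi$.

For a traceless Hermitian matrix $m$ and a small real number $\varepsilon$,
put
$$R(\varepsilon,m)=-(1-n\varepsilon)\sum_{j\geq2}
\frac{\varepsilon^{j-1}}{j}\tr(m^j).$$
This function is real analytic where $|\varepsilon|\,\|m\|<1$, and
$R(0,m)=0$. Because $\tr m=0$,
$$R(1/N,m)=(N-n)\log\det(I-m/N).$$
So (\ref{einstein}) is the equation $\Psi(1/N,\phi)=0$, where
$$\Psi(\varepsilon,\phi)=\log\frac{(\omega_0+\ddb\phi)^d}{\omega_0^d}
+\phi+R(\varepsilon,m(\phi)).$$

Fix $0<\alpha<1$. Then $\Psi$ is a smooth map from a neighborhood of
$(0,0)$ in $\real\times C^{2,\alpha}(F)^K$ to $C^{0,\alpha}(F)^K$. We have
$\Psi(0,0)=0$, and the derivative of $\Psi$ in $\phi$ at this point is
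$\Delta+1$.

Suppose that $\phi$ is $K$-invariant and $(\Delta+1)\phi=0$. By
Matsushima's theorem, the gradient of $\phi$ gives a $K$-invariant
holomorphic vector field. Since $K$ is Zariski dense in $G$, this field is
$G$-invariant, so it vanishes. Thus $\phi$ is constant, and then $\phi=0$.
The operator $\Delta+1$ is elliptic and self-adjoint, and it commutes with
$K$. It is therefore an isomorphism from $C^{2,\alpha}(F)^K$ to
$C^{0,\alpha}(F)^K$.

The implicit function theorem now gives solutions $\phi_\varepsilon$ of
$\Psi(\varepsilon,\phi_\varepsilon)=0$ for all small $\varepsilon$, with
$\phi_\varepsilon\to0$ in $C^{2,\alpha}$. For small $\varepsilon$, the form
$\omega_0+\ddb\phi_\varepsilon$ is positive, so $\phi_\varepsilon$ is
smooth by elliptic regularity. The matrices $m(\phi_\varepsilon)$ are
uniformly bounded. For $\varepsilon=1/N$ with $N$ large, all hypotheses of
Lemma \ref{reduction} hold.
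\end{proof}

\section{Examples}

\subsection{Picard Number Two}

\begin{theorem}\label{main}
Let $N\geq1777$.
\begin{enumerate}
\item[(1)] $X_+(N)$ and $X_-(N)$ are rigid Fano manifolds of Picard number
two that lie in different deformation families.
\item[(2)] They are symplectically deformation equivalent. In particular,
they have the same quantum period and the same Gromov-Witten invariants in
all genera.
\item[(3)] There is an $N_0\geq1777$ such that for $N\geq N_0$, both are
K\"ahler-Einstein, and they are distinct isolated points of the same
K-moduli space.
\end{enumerate}
\end{theorem}

\begin{proof}
The two manifolds are Fano and rigid by Propositions \ref{fano} and
\ref{rigid}. They are not isomorphic by Theorem \ref{distinct} with $r=1$.
Lemma \ref{families}(1) then gives (1). Part (2) follows from Theorems
\ref{equivalent} and \ref{invariance}.

The spinor varieties $F_\pm$ are irreducible Hermitian symmetric spaces of
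$SO(V_\real)$. Their symmetric metrics are K\"ahler-Einstein, and they are
$K$-invariant because $K$ acts through $SO(V_\real)$. By Theorem
\ref{spinor}(2) and (\ref{schur}),
$$H^0(F_\pm,T_{F_\pm})^G=(\Lambda^2V)^G=0.$$
So Theorem \ref{ke} applies to both fibers. By (2), $X_+(N)$ and $X_-(N)$
have the same Chern numbers, and hence the same volume. Lemma
\ref{families}(2) completes the proof of (3).
\end{proof}

Note that for $N\geq N_0$, the two manifolds cannot be joined even by a
chain of $\rat$-Gorenstein families with singular K-semistable members.

\subsection{Products}

\begin{corollary}
For every $r\geq1$, there are $2^r$ rigid K\"ahler-Einstein Fano manifolds
that are all symplectically deformation equivalent, lie in $2^r$ different
deformation families, and form $2^r$ connected components of one K-moduli
space.
\end{corollary}

\begin{proof}
Choose distinct $N_1,\dots,N_r\geq N_0$, and consider the manifolds
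$X_\epsilon$ for $\epsilon\in\{+,-\}^r$. A product of K\"ahler-Einstein
metrics with Einstein constant $1$ is K\"ahler-Einstein. Products of the
diffeomorphisms and paths in Theorem \ref{equivalent} show that the
$X_\epsilon$ are symplectically deformation equivalent. They are rigid, and
by Theorem \ref{distinct} no two are isomorphic. Now apply Lemma
\ref{families}.
\end{proof}

\end{document}
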